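\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Furstenberg sets of horizontal lines and of circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Sharp Furstenberg set estimates are proved for three-parameter families of curves. If $s>5/6$, a planar set containing an $s$-dimensional subset of each member of a $t$-dimensional family of circles, parabolas or sine waves has dimension at least $\min\{s+t,(3s+t)/2,s+1\}$, for every $t$. The sharp Kor\'anyi dimension bound for Furstenberg sets of horizontal lines in the Heisenberg group is found when $t\le s$, when $s>5/6$ and $t\le 1$, and whenever the family of lines has equal Hausdorff and packing dimension. The exceptional set estimate for restricted projections onto lines in $\mathbb{R}^3$ is obtained in sharp form above dimension $3/4$. The proofs turn the planar theorem of Ren and Wang into a system of transport inequalities.
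\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\mathbb{H}$ is $\mathbb{R}^3$ with the group law
\[ p\ast q=\left(p_1+q_1,\;p_2+q_2,\;p_3+q_3+\tfrac12(p_1q_2-p_2q_1)\right). \]
Dimensions of subsets of $\mathbb{H}$ are Hausdorff dimensions in the Kor\'anyi metric $\lVert q^{-1}\ast p\rVert$, where $\lVert p\rVert^4=(p_1^2+p_2^2)^2+16p_3^2$. The horizontal lines are the left cosets of the one-dimensional subspaces of $\mathbb{R}^2\times\{0\}$, and they are the fibres of the vertical projections. They form a smooth $3$-manifold, and dimensions of families of lines refer to a Riemannian metric on it.

Let $0<s\le1$ and $0<t\le3$. Call $A\subseteq\mathbb{H}$ an $(s,t)$-Furstenberg set if there is a family $\mathcal{L}$ of horizontal lines with $\dim\mathcal{L}\ge t$, such that $\dim(A\cap\ell)\ge s$ for all $\ell\in\mathcal{L}$. Put
\[ \Psi(s,t)=\min\left\{s+2t,\;\frac{3(s+t)}{2},\;3s+t,\;1+s+t,\;\frac{3+3s+t}{2},\;3+s\right\}. \]

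\begin{theorem}\label{heis}
An $(s,t)$-Furstenberg set $A\subseteq\mathbb{H}$ satisfies $\dim A\ge\Psi(s,t)$ in each of the following cases:
\begin{enumerate}
\item $t\le s$;
\item $s>5/6$ and $t\le1$;
\item the Hausdorff and packing dimensions of $\mathcal{L}$ both equal $t$.
\end{enumerate}
For all $s$ and $t$ there is an example satisfying \textup{(3)} with $\dim A=\Psi(s,t)$.
\end{theorem}

Harris \cite{harris} proved that if $A$ has positive finite $D$-dimensional measure and $D>3$, then a typical horizontal line through a typical point of $A$ meets $A$ in dimension $D-3$. Theorem~\ref{heis} limits the number of lines with a larger intersection. By case (2), a set meeting a horizontal line of every direction in dimension at least $s>5/6$ has dimension at least $3(1+s)/2$. For $s=1$ this is the Kakeya theorem of Liu \cite{liu}; see also \cite{FPW}.

Horizontal lines are the $1$-jets of parabolas, and the argument applies to the solutions of any third order equation
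\begin{equation}\label{ode} f'''=\Theta(x,f,f',f''), \end{equation}
where $\Theta$ is continuous, and locally Lipschitz in its last three variables. Parabolas solve $f'''=0$, sine waves solve $f'''=-f'$, and arcs of circles solve $f'''=3f'(f'')^2/(1+(f')^2)$. For the plane curves themselves, every value of $t$ can be treated with no regularity assumption.

\begin{theorem}\label{curves}
Let $5/6<s\le1$ and $0<t\le3$. Let $\mathcal{F}$ be a family of solutions of \eqref{ode} on a compact interval, of dimension at least $t$ in the $C^2$ metric. If $A\subseteq\mathbb{R}^2$ meets the graph of every $f\in\mathcal{F}$ in dimension at least $s$, then
\[ \dim A\ge\min\left\{s+t,\;\frac{3s+t}{2},\;s+1\right\}. \]
In particular, this holds for $(s,t)$-Furstenberg sets of circles.
\end{theorem}

\begin{theorem}\label{proj}
Let $\gamma$ be a $C^3$ curve in $S^2$ with $\det(\gamma,\gamma',\gamma'')\ne0$, and let $\pi_x(p)=\gamma(x)\cdot p$. If $A\subseteq\mathbb{R}^3$ is analytic and $0<d\le\min\{\dim A,1\}$, then
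\[ \dim\{x:\dim\pi_x(A)<d\}\le\max\{2d-\dim A,\;3/4\}. \]
\end{theorem}

For straight lines, the bound in Theorem~\ref{curves} is the Furstenberg set theorem of Ren and Wang \cite{RW}, which builds on the work of Orponen and Shmerkin \cite{OS}. It was extended to transversal (essentially two-parameter) families of curves in \cite{OPY}. Lines are parabolas, and an inversion turns them into circles, so the known examples for lines show that Theorem~\ref{curves} is sharp. Likewise, sets lying in a plane show that Theorem~\ref{proj} is sharp when $2d-\dim A\ge3/4$.

For circles, the case $s=1$ goes back to Wolff \cite{wolff}, and the range $t\le s$ was settled by F\"assler, Liu and Orponen \cite{FLO}. Estimates for larger $t$ are given in \cite{GHORT}. In the setting of Theorem~\ref{proj}, the bound $d$ is due to Pramanik, Yang and Zahl \cite{PYZ}, and the bound $1+(d-\dim A)/3$ to Gan, Guth and Maldague \cite{GGM}. I am not aware of an earlier sharp result for circles in the range $s<t\le 2-s$. Recent theorems under additional hypotheses on the directions can be found in \cite{OS26,CSWZ}.

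These results do not settle the problems for all parameters. I expect that $\dim A\ge\Psi(s,t)$ always holds in Theorem~\ref{heis}, but this is not proved here. Theorem~\ref{curves} is false for parabolas when $s<1/2$ (Remark~\ref{smalls}), and the range $1/2\le s\le5/6$ remains open. The thresholds $5/6$ and $3/4$ come only from Lemma~\ref{nocross}.

The proof records how many values the quantities $f(x)$, $f'(x)$, $f''(x)$ and $x$ take at four independent resolutions. Kor\'anyi balls correspond to one choice of resolutions; this is the duality between balls and planks from \cite{FO,harris}, which originates in \cite{liu}. Multi-scale branching functions are used as in \cite{OS,RW}, and the idea of letting them depend on several scales at once is taken from Cohen, Pohoata and Zakharov \cite{CPZ}. In Section~\ref{densities}, the derivatives of the branching function are shown to behave like densities of particles in three lanes which move at different speeds. The planar theorem forces particles to pass from one lane to the next. In Section~\ref{bounds}, it is shown that for large $s$ a particle in the third lane cannot pass a lasting vacancy in the first. This leaves two lanes, which are handled by a continuous version of an inequality of Besicovitch for sumsets \cite{besicovitch}. The theorems are deduced in Section~\ref{dimensions}.

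\section{Preliminaries}

Write $|P|_\delta$ for the $\delta$-covering number of $P$. A nonempty set $P$ is a $(\delta,s,K)$-set if $|P\cap B|_\delta\le Kr^s|P|_\delta$ for every ball $B$ of radius $r\ge\delta$. Non-vertical lines in the plane are identified with their pairs of coefficients. The only deep result used below is the following one, stated here in dual form.

\begin{theorem}[{\cite[Theorem~4.1]{RW}}]\label{renwang}
Given $0<s\le1$, $0<t\le2$ and $\epsilon>0$, there is $\eta>0$ such that the following is true for all small $\delta$. Let $L$ be a $(\delta,t,\delta^{-\eta})$-set of lines with coefficients $O(1)$. For $l\in L$, let $Y(l)\subseteq[0,1]\times\mathbb{R}$ be a $(\delta,s,\delta^{-\eta})$-set within distance $O(\delta)$ of $l$. Then
\[ \Big|\bigcup_{l\in L}Y(l)\Big|_\delta\ge\delta^{\epsilon-\min\{s+t,(3s+t)/2,s+1\}}. \]
\end{theorem}

Fix a set $\mathcal{F}$ of solutions of \eqref{ode} on $[0,1]$ which is bounded in $C^2$. Let $e_0,\dots,e_3$ be the standard basis of $\mathbb{R}^4$, let $\vee$ and $\wedge$ be the coordinatewise maximum and minimum, and let
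\[ \mathcal{W}=\{z\in\mathbb{R}^4: 0\le z_0-z_1\le z_3,\quad 0\le z_1-z_2\le z_3\}. \]
This is a convex cone, closed under $\vee$. For $z\in\mathcal{W}$ and $0<\delta<1$, define a partition $\mathcal{P}_\delta(z)$ of $\mathcal{F}\times[0,1)$. The cell of $(f,x)$ is specified by the dyadic interval $I\ni x$ of length $\sim\delta^{z_3}$, and by the dyadic intervals of length $\sim\delta^{z_i}$ containing $f^{(i)}(x_I)$ for $i=0,1,2$. Here $x_I$ is the left endpoint of $I$.

Suppose that $\Delta$ is a difference of two members of $\mathcal{F}$, and that $|\Delta^{(i)}|\lesssim\delta^{z_i}$ for $i=0,1,2$ at one point of $I$. By Gr\"onwall's inequality, $|\Delta''|+|\Delta'''|\lesssim\delta^{z_2}$ on $I$. Integrating twice and using $z\in\mathcal{W}$ gives
\begin{equation}\label{stable} |\Delta^{(i)}|\lesssim\delta^{z_i}\quad(i=0,1,2),\qquad|\Delta'''|\lesssim\delta^{z_2}\qquad\text{on all of }I. \end{equation}
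So, up to bounded overlap, $x_I$ may be replaced by any point of $I$. It follows that if $z\le z'$, then a cell of $\mathcal{P}_\delta(z')$ meets $O(1)$ cells of $\mathcal{P}_\delta(z)$, and a cell of $\mathcal{P}_\delta(z)$ meets $O(\delta^{-|z'-z|_1})$ cells of $\mathcal{P}_\delta(z')$. Also, for any $z,z'\in\mathcal{W}$, the intersection of a cell of $\mathcal{P}_\delta(z)$ and a cell of $\mathcal{P}_\delta(z')$ meets $O(1)$ cells of $\mathcal{P}_\delta(z\vee z')$.

\begin{lemma}\label{uniform}
Let $\delta=\delta_n\to0$, let $\mathbb{P}=\mathbb{P}_n$ be probability measures on $\mathcal{F}\times[0,1)$, and let $G=G_n$ be events with $\mathbb{P}(G)\ge\delta^{o(1)}$. Along a subsequence, there are events $G'\subseteq G$ with $\mathbb{P}(G')\ge\delta^{o(1)}$ and a Lipschitz function $H:\mathcal{W}\to[0,\infty)$, such that $\mathbb{P}'=\mathbb{P}(\,\cdot\mid G')$ has the following property. For rational $z^1,\dots,z^m\in\mathcal{W}$, every non-null cell of the common refinement of the $\mathcal{P}_\delta(z^j)$ has $\mathbb{P}'$-measure $\delta^{H(z^1\vee\dots\vee z^m)+o(1)}$. Moreover $H(z)=H(z\vee0)$, and
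\begin{align}
0\le H(z')-H(z)&\le|z'-z|_1&&\text{if }z\le z',\label{lip}\\
H(z\vee z')+H(z\wedge z')&\le H(z)+H(z')&&\text{if }z\wedge z'\in\mathcal{W}.\label{submod}
\end{align}
\end{lemma}

\begin{proof}
Consider first $m$ partitions, each with $\delta^{-O(1)}$ cells. By dyadic pigeonholing there are numbers $p_1,\dots,p_m$, and a subset of $G$ of measure $\kappa\ge\delta^{o(1)}$, on which the cell of the $j$th partition has measure in $[p_j,2p_j)$. At most $1/p_j$ such cells exist. Repeatedly delete any cell of the $j$th partition, for any $j$, whose remaining measure is positive but less than $\kappa p_j/(2m)$. The total loss is at most $\kappa/2$, and the surviving cells of each partition have equal measure up to a factor $\delta^{o(1)}$.

Apply this to an exhaustion of the common refinements in the statement, with $m\to\infty$ slowly, and take a diagonal subsequence. This defines $H$ at rational points. The overlap properties above identify the exponents of the refinements and give \eqref{lip}, so $H$ extends continuously. A negative coordinate $z_i$ splits each cell into $O(1)$ parts, so $H(z)=H(z\vee 0)$. The Shannon entropy of $\mathcal{P}_\delta(z)$ under $\mathbb{P}'$ is $(H(z)+o(1))\log(1/\delta)$, and \eqref{submod} is the submodularity of entropy.
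\end{proof}

In the next two sections, $H$ is a function obtained from Lemma~\ref{uniform}. Define
\[ C(u)=H(u,u,u,0),\qquad\sigma(v)=\lim_{N\to\infty}\left(H(N,N,N,v)-C(N)\right). \]
These measure the size of the family of curves and of the set of points on one curve. By \eqref{lip} and \eqref{submod}, the limit exists, $\sigma(0)=0$, $0\le\sigma'\le1$, and
\begin{equation}\label{sigma} H(z+he_3)-H(z)\ge\sigma(z_3+h)-\sigma(z_3)\qquad(z\in\mathcal{W},\ h\ge0). \end{equation}
Say that $H$ is \emph{independent} if equality always holds in \eqref{sigma}.

\section{Densities}\label{densities}

For $w\in\mathbb{R}$ and $v\ge0$, put
\[ z(w,v)=(w+v,\,w,\,w-v,\,v),\qquad\Gamma(w,v)=H(z(w,v)), \]
so that $\Gamma(w,0)=C(w)$. These points lie on the boundary of $\mathcal{W}$, so Rademacher's theorem does not give differentiability of $H$ there. The next lemma is a substitute.

\begin{lemma}\label{transport}
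There are measurable $\rho_0,\dots,\rho_3:\mathbb{R}\times(0,\infty)\to[0,1]$ such that, as distributions,
\begin{gather}
\partial_w\Gamma=\rho_0+\rho_1+\rho_2,\qquad\partial_v\Gamma=\rho_0-\rho_2+\rho_3,\label{grad}\\
(\partial_v+\partial_w)\rho_2\le0,\qquad\partial_v\rho_1+(\partial_v+\partial_w)\rho_2\le0,\qquad\partial_w\rho_3\le0.\label{trans}
\end{gather}
The derivatives $(\partial_v-\partial_w)\rho_0$, $\partial_v\rho_1$ and $(\partial_v+\partial_w)\rho_2$ are measures of finite variation on bounded sets. If $\zeta\in\mathbb{R}^4$ and $\zeta_3\ge\max\{\zeta_0-\zeta_1,\zeta_1-\zeta_2\}$, then as $h\to0^+$,
\begin{equation}\label{diff} \frac{H(z(w,v)+h\zeta)-H(z(w,v))}{h}\to\sum_{i=0}^3\zeta_i\rho_i(w,v)\qquad\text{in }L^1_{\mathrm{loc}}. \end{equation}
\end{lemma}

\begin{proof}
Let $H_\eta(z)=\int H(z+\eta y)\phi(y)\,dy$, where $\phi$ is a smooth probability density with compact support in the interior of $\mathcal{W}$. Then $0\le\partial_iH_\eta\le1$, and $m_{ij}:=-\partial_i\partial_jH_\eta\ge0$ for $i\ne j$ by \eqref{submod}. On the half-plane parametrised by $z(w,v)$, and on its translates inside $\mathcal{W}$,
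\begin{align*}
\partial_w(\partial_3H_\eta)&=-m_{03}-m_{13}-m_{23},&(\partial_v+\partial_w)(\partial_2H_\eta)&=-2m_{02}-m_{12}-m_{23},\\
\partial_v(\partial_1H_\eta)&=-m_{01}+m_{12}-m_{13},&(\partial_v-\partial_w)(\partial_0H_\eta)&=m_{01}+2m_{02}-m_{03}.
\end{align*}
Integrating the first three identities, in order, shows that all six $m_{ij}$ have bounded integrals over bounded sets of $(w,v)$, uniformly in $\eta$ and in the translate. Let $\rho_i$ be weak* limits of $(\partial_iH_\eta)(z(w,v))$ along a sequence $\eta\to0$. All assertions except \eqref{diff} follow.

For each $i$, choose a vector $\tau^i$ parallel to the half-plane with $\tau^i_i=\zeta_i$. The derivative of $\partial_iH_\eta$ in the direction $\zeta-\tau^i$ involves only the $m_{ij}$ with $j\ne i$. Hence, with $z=z(w,v)$ and $(w,v)$ in a compact subset of $\{v>0\}$,
\[ \frac{H_\eta(z+h\zeta)-H_\eta(z)}{h}=\sum_i\zeta_i\int_0^1\partial_iH_\eta(z+\lambda h\tau^i)\,d\lambda+O_{L^1}(h), \]
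uniformly in $\eta$. Let $\eta\to0$. The integrals become averages of translates of $\rho_i$, and these converge to $\rho_i$ in $L^1_{\mathrm{loc}}$ as $h\to0$.
\end{proof}

By \eqref{diff} and \eqref{sigma},
\begin{equation}\label{rho3} \rho_3(w,v)\ge\sigma'(v)\quad\text{a.e., with equality if $H$ is independent.} \end{equation}
Also $\rho_2=0$ a.e.\ on $\{w<v\}$, since $H(z)=H(z\vee0)$.

\begin{lemma}\label{rule}
For $i=0,1$, at almost every $(w,v)$,
\begin{equation}\label{local} \rho_{i+1}>0\ \text{ and }\ \rho_3>0\quad\Longrightarrow\quad\rho_i\ge\min\{1,\rho_{i+1}+\rho_3\}. \end{equation}
\end{lemma}

\begin{proof}
Along some sequence $h\to0$, the convergence in \eqref{diff} holds almost everywhere for all rational $\zeta$ at once. Since $H$ is Lipschitz, it is then locally uniform in $\zeta$. Fix such a point, with $\rho_{i+1},\rho_3>0$, and fix $\epsilon>0$. Choose $h<v/2$ so that the error in \eqref{diff} is at most $\epsilon$ for $|\zeta|\le10$. After moving $w$, $v$ and $h$ by at most $\epsilon h$ they may be assumed rational, with error $O(\epsilon)$.

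Put $y=z(w,v)+he_2$ if $i=0$, and $y=z(w,v)$ if $i=1$. The points
\[ y^{\lambda,\mu}=y+\lambda h(e_i+e_{i+1})+\mu he_3\quad(0\le\lambda,\mu\le1),\qquad y^*=y+h(e_i+e_3) \]
lie in $\mathcal{W}$. With $\tau=\rho_i+\rho_{i+1}$, they satisfy
\[ \frac{H(y^{\lambda,\mu})-H(y)}{h}=\lambda\tau+\mu\rho_3+O(\epsilon),\qquad\frac{H(y^*)-H(y)}{h}=\rho_i+\rho_3+O(\epsilon). \]
Take $n$ large, and let $r=\delta^h$. Let $Q$ be a non-null cell of $\mathcal{P}_\delta(y)$ with interval $I$, and let $g$ be a curve occurring in $Q$. To $(f,x)\in Q$, with $\Delta=f-g$, associate the line and the point
\[ \xi\mapsto\delta^{-y_i}\left(\Delta^{(i)}(x_I)+\Delta^{(i+1)}(x_I)|I|\xi\right),\qquad\left(\frac{x-x_I}{|I|},\;\delta^{-y_i}\Delta^{(i)}(x)\right). \]
The coefficients of the line are $O(1)$. By \eqref{stable} and Taylor's theorem, the point is within $O(\delta^{2v+y_2-y_i})=O(r)$ of the line.

Inside $Q$, up to bounded overlap, a cell of $\mathcal{P}_\delta(y^{\lambda,\mu})$ specifies the line to within $r^\lambda$ and the first coordinate of the point to within $r^\mu$. A cell of $\mathcal{P}_\delta(y^*)$ specifies the point to within $r$. Apply Lemma~\ref{uniform}, with $\lambda$ and $\mu$ in a finite rational $\epsilon$-net. It shows that the lines coming from non-null cells form an $(r,\tau,r^{-O(\epsilon)})$-set, that each has an $(r,\rho_3,r^{-O(\epsilon)})$-set of associated points, and that these points are covered by $r^{-\rho_i-\rho_3-O(\epsilon)}$ squares of side $r$. Theorem~\ref{renwang}, with $\epsilon\to0$, gives $\rho_i\ge\min\{\tau,(\tau+\rho_3)/2,1\}$. Since $\rho_{i+1}>0$, this is \eqref{local}.
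\end{proof}

One may think of $v$ as time, and of $\rho_0,\rho_1,\rho_2$ as densities of particles with velocities $-1,0,1$. By \eqref{trans}, particles can move to a lane of smaller index or disappear, and \eqref{local} says when they must move.

The line $\{(p-v,v):v>0\}$ will be called \emph{column $p$}, and the line $\{(u+v,v):v>0\}$ will be called \emph{ray $u$}. A point is \emph{regular} if it is a Lebesgue point of every $\rho_i$ at which \eqref{rho3} and \eqref{local} hold. A line is regular if almost all of its points are. Almost all columns, rays and vertical lines are regular.

From now on, a superscript $\eta$ denotes the average of a function over $(w,v)+\eta\zeta$, where $\zeta\in\mathbb{R}^2$ has a fixed smooth density supported in $\{0<\zeta_1<\zeta_2<1\}$. The averages satisfy \eqref{grad} and \eqref{trans}, and converge at regular points. This gives three facts.
\begin{itemize}
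\item The formulas \eqref{grad} may be integrated along regular lines. In particular, the $v$-derivative of $\Gamma$ is $\rho_3-\rho_1-2\rho_2$ along a column, and $2\rho_0+\rho_1+\rho_3$ along a ray.
\item Among the regular points of a ray, $\rho_2$ is non-increasing in $v$.
\item Among the regular points of a vertical segment disjoint from $\supp\rho_2$, the function $\rho_1$ is non-increasing in $v$.
\end{itemize}
Here and below, supports are essential supports. Call $a\ge0$ a \emph{barrier} if $\rho_2=0$ a.e.\ on $\{w-v<a<w\}$. The barriers form a closed set containing $0$. For $p\ge a$, define
\[ \Phi(p,a)=\int_0^{p-a}(\rho_1+2\rho_2)(p-v,v)\,dv,\qquad E_a(p)=1-\esssup_{0<v<p-a}\rho_0(p-v,v). \]
Let $\Phi^\eta$ be defined in the same way from the $\rho_i^\eta$, and let $C^\eta=\Gamma^\eta(\cdot,0)$.

\begin{lemma}\label{column}
For $p\ge a$,
\begin{equation}\label{smooth} \frac{d}{dp}\left(C^\eta(p)-\Phi^\eta(p,a)\right)\ge\max_{0\le v\le p-a}\rho_0^\eta(p-v,v)-\rho_2^\eta(a,p-a). \end{equation}
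If $a$ is a barrier, $a\le b<p$, column $p$ is regular, and either $b=a$ or column $b$ is regular, then
\begin{equation}\label{count} C(p)-\Phi(p,a)\ge C(b)-\Phi(b,a)+\int_b^p(1-E_a). \end{equation}
\end{lemma}

\begin{proof}
Omit the superscripts, and use the coordinates $(p,v)$ with $p=w+v$. Equality of the mixed partial derivatives of $\Gamma$, together with \eqref{trans}, gives
\[ \partial_v(\rho_0+\rho_1+\rho_2)+\partial_p(\rho_1+2\rho_2)=\partial_p\rho_3\le0,\qquad\partial_v(\rho_1+\rho_2)+\partial_p(\rho_1+2\rho_2)\le0. \]
Integrate the first inequality over $[0,v_1]$ and the second over $[v_1,p-a]$. The sum is
\[ \rho_0|_{v=v_1}+(\rho_1+\rho_2)|_{v=p-a}+\int_0^{p-a}\partial_p(\rho_1+2\rho_2)\,dv\le C'(p), \]
which rearranges to \eqref{smooth}. If $a$ is a barrier then $\rho_2^\eta(a,\cdot)=0$, by the choice of the averaging density. Integrating \eqref{smooth} and applying Fatou's lemma gives \eqref{count}.
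\end{proof}

\section{Lower bounds}\label{bounds}

Suppose that $\rho_2>0$ at a regular point $(w,v)$ of a regular ray. Then $\rho_2>0$ at almost all earlier points of the ray, and two applications of \eqref{local} give $\rho_1\ge\sigma'$ and $\rho_0\ge\sigma'$ there. Integrating, and using the continuity of $\Gamma$, yields
\begin{equation}\label{ray} \Gamma(w,v)\ge C(w-v)+4\sigma(v)\qquad\text{for all }(w,v)\in\supp\rho_2. \end{equation}

\begin{lemma}\label{nocross}
Suppose that $\sigma(v)\ge sv$ on $[0,V]$, where either $s>5/6$, or $s>3/4$ and $H$ is independent. Then almost every $p\in(0,V)$ has the following property. If $a<p$ is a barrier and $E_a(p)>0$, then $\rho_2=0$ at almost every point of column $p$ with $w>a$, and $\rho_2=0$ a.e.\ in the open set
\[ \Omega_{a,p}=\{(w,v):w>a,\ w-v<p<w+v\}. \]
In particular, $p$ is a barrier.
\end{lemma}

\begin{proof}
Let column $p$ be regular, and let $a<p$ be a barrier with $E_a(p)>0$. Suppose that $\rho_2>0$ at a regular point $(p-v,v)$, where $u:=p-2v>a$ and the vertical line $w=u$ is regular. The value $\Gamma(u,2v)$ will be estimated in two ways.

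On column $p$, up to time $2v$, the inequality $\rho_0<1$ holds almost everywhere. By \eqref{local} this forces $\rho_1\le1-\rho_3$, so $\rho_3-\rho_1\ge2\sigma'-1$. Starting from \eqref{ray} at $(p-v,v)$ and following the column gives
\[ \Gamma(u,2v)\ge C(u)+4\sigma(v)+2\left(\sigma(2v)-\sigma(v)\right)-v-\int_v^{2v}2\rho_2(p-v',v')\,dv'. \]
Following the vertical line instead gives
\[ \Gamma(u,2v)=C(u)+\int_0^{2v}(\rho_0+\rho_3)(u,v')\,dv'-\int_0^{2v}\rho_2(u,v')\,dv'. \]
For $v<v'<2v$, the point $(u,2(v'-v))$ precedes $(p-v',v')$ on the same ray. Hence the $\rho_2$ integral in the first formula is at most the one in the second. Therefore
\[ 2\sigma(v)+2\sigma(2v)-v\le\int_0^{2v}(\rho_0+\rho_3)(u,v')\,dv'. \]
The right-hand side is at most $4v$, which gives $6s\le5$. If $H$ is independent it is at most $2v+\sigma(2v)$, which gives $4s\le3$. Both contradict the hypothesis.

Thus $\rho_2=0$ a.e.\ on the part of column $p$ with $w-v>a$. On the part with $w-v<a<w$, the same is true because $a$ is a barrier. Every point of $\Omega_{a,p}$ with $w-v>a$ lies on a ray which has already crossed the first part. So monotonicity along rays and the barrier property give $\rho_2=0$ a.e.\ in $\Omega_{a,p}$. This set contains $\{w-v<p<w\}$.
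\end{proof}

The next lemma is the sumset inequality mentioned in the introduction.

\begin{lemma}\label{sumset}
Let $s>0$ and suppose that $\sigma(v)\ge sv$ on $[0,V]$. Let $E,M:[0,V]\to[0,1]$ be measurable, and suppose that
\begin{equation}\label{pair} E(p)+M(w)+\sigma'(p-w)\le1 \end{equation}
for almost all pairs $w<p$ at which all three terms are positive. If both supports lie in $[\alpha,\beta]$, with $\alpha\in\supp M$ and $\beta\in\supp E$, then
\[ \int(E+M)\le(1-s)(\beta-\alpha). \]
\end{lemma}

\begin{proof}
Let $c(v)=v-\sigma(v)$, so that $c(v)\le(1-s)v$. For almost every $w$ with $M(w)>0$, the inequality $E(p)\le1-\sigma'(p-w)$ holds for a.e.\ $p>w$. The same is true with the roles of $E$ and $M$ exchanged. By continuity, for $w\le w'\le p$,
\begin{equation}\label{legs}
\begin{aligned}
\int_{w'}^pE&\le c(p-w')&&\text{if }w'\in\supp M,\\
\int_w^{w'}M&\le c(p-w)-c(p-w')&&\text{if }p\in\supp E.
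\end{aligned}
\end{equation}

Let $Z=\supp E\cap\supp M$, and let $y\in Z$ be a Lebesgue point of $E$ and $M$. Then $E(y)\le1-s$ and $M(y)\le1-s$ by \eqref{legs}. Suppose that both values are positive, and let $0<\epsilon<s$. For small $h$, the set of $v\in[0,h]$ with $\sigma'(v)\ge s-\epsilon$ has measure at least $\epsilon h$. So \eqref{pair} applies to some pair $(w,w+v)$ with such a $v$, and with $M(w)$ and $E(w+v)$ arbitrarily close to $M(y)$ and $E(y)$. It follows that $E+M\le1-s$ a.e.\ on $Z$.

Now consider a component of $(\alpha,\beta)\setminus Z$. Its left endpoint is in $\supp M$, and its right endpoint is in $\supp E$. Inside the component the two supports are disjoint and relatively closed, so they form a locally finite sequence of alternating runs. Pair each run of $\supp M$ with the following run of $\supp E$, using an endpoint of the component as a run if the first or last run has no partner. This gives intervals $[w,p]$ with disjoint interiors, which cover both supports in the component. Each has $p\in\supp E$, and contains a point $w'\in\supp M$ such that $E=0$ a.e.\ on $[w,w']$ and $M=0$ a.e.\ on $[w',p]$. Adding the two inequalities in \eqref{legs} gives $\int_w^p(E+M)\le(1-s)(p-w)$. Summing over the intervals and the components proves the lemma.
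\end{proof}

\begin{proposition}\label{main}
Under the hypotheses of Lemma~\ref{nocross}, for each $\epsilon>0$ there are $0\le a\le b\le V$ and $0\le l\le b-a$ such that
\begin{equation}\label{mainineq} \Gamma(0,V)-\sigma(V)\ge V-b+\frac{C(a)+C(b)+(b-a)-(1-s)l}{2}-\epsilon. \end{equation}
If $\sigma'=1$ a.e.\ on $(1,V)$, then $l\le1$.
\end{proposition}

\begin{proof}
If column $p$ is regular, integrating along it gives
\begin{equation}\label{start} \Gamma(0,p)-\sigma(p)\ge C(p)-\Phi(p,0). \end{equation}
If $E_0=0$ a.e.\ on $(0,V)$, then \eqref{count} gives \eqref{mainineq} with $a=b=l=0$. Otherwise, choose a density point $b<V$ of $\{E_0>0\}$, with $E_0(b)>0$ and $\int_b^VE_0\le\epsilon$, such that column $b$ is regular and Lemma~\ref{nocross} applies to it. Put
\[ M(w)=\rho_1(w,b-w)\qquad(0<w<b). \]
By Lemma~\ref{nocross}, $\Phi(b,0)=\int M$. Using \eqref{count} in \eqref{start}, and letting $p\to V$, gives
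\begin{equation}\label{first} \Gamma(0,V)-\sigma(V)\ge C(b)-\int M+V-b-\epsilon. \end{equation}

Let $a$ be the largest barrier in $[0,b]$ such that $M=0$ a.e.\ on $[0,a]$. If $a=b$, then \eqref{first} is the required bound. Suppose that $a<b$, and let $E=E_a\chi_{[a,b]}$. Since $\Phi(b,a)=\int M$, the inequality \eqref{count} on $[a,b]$ gives
\begin{equation}\label{second} C(b)-\int M\ge C(a)+(b-a)-\int E. \end{equation}

The hypotheses of Lemma~\ref{sumset} will now be checked. Since $E_a\ge E_0$, the point $b$ is in $\supp E$. Almost every $p$ with $E(p)>0$ is a barrier, so by the maximality of $a$, the function $M$ does not vanish a.e.\ on $[0,p]$. Hence both supports lie in $[\alpha,b]$, where $\alpha=\min\supp M\ge a$.

For almost every pair $a<w<p<b$ with $E(p)>0$, there is $p'\in(w,p)$ with $E(p')>0$ to which Lemma~\ref{nocross} applies. The vertical segment from $(w,p-w)$ to $(w,b-w)$ lies in $\Omega_{a,p'}$, which is disjoint from $\supp\rho_2$. Therefore, almost everywhere,
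\[ \rho_1(w,p-w)\ge M(w),\qquad\rho_0(w,p-w)\le1-E(p)<1. \]
Together with \eqref{rho3} and \eqref{local}, this gives \eqref{pair}.

Lemma~\ref{sumset} yields $\int(E+M)\le(1-s)l$, where $l=b-\alpha$. Adding $C(b)-\int M$ to both sides of \eqref{second}, and substituting into \eqref{first}, proves \eqref{mainineq}. Finally, if $l>1$ and $\sigma'=1$ on $(1,V)$, then \eqref{pair} fails on a set of pairs of positive measure near $(\alpha,b)$.
\end{proof}

The remaining two estimates do not require $s$ to be large.

\begin{proposition}\label{small}
If $C(u)\ge tu$ and $\sigma(u)\ge tu$ on $[0,V]$, then $\Gamma(0,V)-\sigma(V)\ge tV$.
\end{proposition}

\begin{proof}
By continuity, it suffices to prove the bound with $V$ replaced by any $p<V$ for which column $p$ is regular. If $\Phi(p,0)=0$, use \eqref{start}. Otherwise, given $\epsilon>0$, choose a regular point $(w,v)$ of the column with $w>0$, lying on a regular vertical line, such that $\rho_1+\rho_2>0$ there and $\int_v^p(\rho_1+2\rho_2)(p-v',v')\,dv'\le\epsilon$.

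Let $\tau$ be the largest $v'\le v$ with $(w,v')\in\supp\rho_2$, or $\tau=0$ if there is none. If $\tau<v$ then $\rho_1(w,v)>0$. By monotonicity, $\rho_1>0$ almost everywhere on the vertical segment between times $\tau$ and $v$. By \eqref{local}, $\partial_v\Gamma\ge2\sigma'$ on this segment. With \eqref{ray}, this gives
\[ \Gamma(w,v)\ge C(w-\tau)+2\sigma(\tau)+2\sigma(v). \]
Following the column from $(w,v)$ to $(0,p)$,
\[ \Gamma(0,p)-\sigma(p)\ge C(w-\tau)+2\sigma(\tau)+\sigma(v)-\epsilon\ge tp-\epsilon.\qedhere \]
\end{proof}

Given $s$ and $t$, choose $\kappa>0$ such that the numbers
\[ \theta_i=\min\{1,\max\{0,\kappa-is\}\}\qquad(i=0,1,2) \]
have sum $t$. Considering the possible positions of $\kappa$ relative to $s$, $2s$, $1$ and $1+s$ shows that
\begin{equation}\label{theta} s+2\theta_0+\theta_1=\Psi(s,t),\qquad\theta_0=\min\left\{t,\;\frac{s+t}{2},\;s+\frac t3,\;1\right\}. \end{equation}

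\begin{proposition}\label{regular}
If $C(u)=tu$ on $[0,2]$ and $\sigma(v)\ge sv$ on $[0,1]$, then $\Gamma(1,1)\ge\Psi(s,t)$.
\end{proposition}

\begin{proof}
By the finite variation in Lemma~\ref{transport}, for $i\le2$ the functions $\rho_i(\cdot,v)$ converge in $L^1_{\mathrm{loc}}$ to some $\bar\rho_i$, as $v\to0$ outside a null set. By \eqref{grad}, $\bar\rho_0+\bar\rho_1+\bar\rho_2=t$ a.e.\ on $[0,2]$. For any $\epsilon>0$, the set $\{\sigma'\ge s-\epsilon\}$ has positive measure in every neighbourhood of $0$. Passing to the limit in \eqref{local} shows that, almost everywhere and for $i=0,1$, either $\bar\rho_{i+1}=0$ or $\bar\rho_i\ge\min\{1,\bar\rho_{i+1}+s\}$.

If $\bar\rho_0<\theta_0$, these conditions force $\bar\rho_1\le\theta_1$ and $\bar\rho_2\le\theta_2$. If $\bar\rho_2>\theta_2$, they force $\bar\rho_1\ge\theta_1$ and $\bar\rho_0\ge\theta_0$. Either case contradicts the value of the sum. So $\bar\rho_0\ge\theta_0$ and $\bar\rho_0+\bar\rho_1\ge\theta_0+\theta_1$ a.e.\ on $[0,2]$.

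Integrating along column $2$ gives $\Gamma^\eta(1,1)\ge C^\eta(2)-\Phi^\eta(2,1)+\sigma(1)-O(\eta)$. Apply \eqref{smooth} with $a=1$, take $v=0$ in the maximum, and use $\rho_2^\eta(1,v)\le\rho_2^\eta(1-v,0)$. In the limit $\eta\to0$,
\[ \Gamma(1,1)\ge\sigma(1)+C(1)+\int_1^2\bar\rho_0-\int_0^1\bar\rho_2=\sigma(1)+\int_0^1(\bar\rho_0+\bar\rho_1)+\int_1^2\bar\rho_0. \]
This is at least $s+2\theta_0+\theta_1=\Psi(s,t)$.
\end{proof}

\section{Dimensions}\label{dimensions}

The following observation transfers non-concentration from $\mathbb{P}$ to $H$. Let $z\le z'$ be rational, and suppose that $\mathbb{P}(Q\cap Q')\le\delta^{\alpha-o(1)}\mathbb{P}(Q)$ for all cells $Q\in\mathcal{P}_\delta(z)$ and $Q'\in\mathcal{P}_\delta(z')$. Then
\begin{equation}\label{transfer} H(z')\ge H(z)+\alpha. \end{equation}
Indeed, one of the $\delta^{-H(z)+o(1)}$ cells $Q$ with $\mathbb{P}'(Q)>0$ has $\mathbb{P}(Q)\le\delta^{H(z)-o(1)}$, and $\mathbb{P}'\le\delta^{-o(1)}\mathbb{P}$.

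\begin{proof}[Proof of Theorem~\ref{curves}]
Let $d>\dim A$. Decrease $s$ and $t$ slightly, keeping $s>5/6$. After an affine change of variable and a countable decomposition, it may be assumed that the interval is $[0,1]$, that $\mathcal{F}$ is bounded in $C^2$, that $\mathcal{H}^t_\infty(\mathcal{F})>0$, and that
\[ \mathcal{H}^s_\infty\{x\in[0,1):(x,f(x))\in A\}\gtrsim1\qquad(f\in\mathcal{F}). \]
For circles, the decomposition is into arcs which are graphs after a rotation.

Cover $A$ by balls of small dyadic radii $r_j$, with $\sum r_j^d\le1$. Let $A_k$ be the union of those of radius $2^{-k}$, of which there are at most $2^{kd}$. Two applications of the p\mbox{}igeonhole principle give a large $k$, and a subfamily of $\mathcal{H}^t_\infty$-content $\gtrsim k^{-2}$, in which every $f$ satisfies $\mathcal{H}^s_\infty\{x:(x,f(x))\in A_k\}\gtrsim k^{-2}$.

Let $\delta=2^{-k}$. Apply the construction in Frostman's lemma, stopped at scale $\delta^2$, first to the subfamily and then to each of these sets. This gives a finitely supported probability measure $\mathbb{P}$ on pairs with $(x,f(x))\in A_k$, such that
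\[ \mathbb{P}(f\in B)\lesssim k^2r^t,\qquad\mathbb{P}(x\in I\mid f)\lesssim k^2r^s \]
for balls $B$ and intervals $I$ of size $r\ge\delta^2$. Do this along a sequence $k\to\infty$, and let $H$ be given by Lemma~\ref{uniform}. By \eqref{transfer},
\begin{equation}\label{frostman} C(u)\ge tu\quad(0\le u\le2),\qquad\sigma(v)\ge sv\quad(0\le v\le1). \end{equation}

A $\delta$-ball containing $(x,f(x))$ determines the cell of $\mathcal{P}_\delta(1,0,0,1)$ up to $O(1)$ choices, so $\Gamma(0,1)\le d$. By Proposition~\ref{main} with $V=1$, and since $l\le b-a$,
\begin{equation}\label{planar} \Gamma(0,1)-\sigma(1)\ge\inf_{0\le a\le b\le1}\left(ta+\frac{s+t}{2}(b-a)+1-b\right)=\min\left\{t,\frac{s+t}{2},1\right\}. \end{equation}
Since $\sigma(1)\ge s$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{proj}]
The functions $x\mapsto\pi_x(p)$ solve a linear equation of the form \eqref{ode}, and the $C^2$ distance between them is locally comparable to the distance in $\mathbb{R}^3$. Suppose that the theorem fails. Then there are $s>\max\{2d-\dim A,3/4\}$ and $d'<d$ such that the set of $x$ with $\dim\pi_x(A)<d'$ has positive $\mathcal{H}^s_\infty$-content in a compact interval, which may be taken to be $[0,1]$.

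Let $\mu$ be a compactly supported Frostman probability measure on $A$, of exponent $t<\dim A$. Pigeonholing as above gives arbitrarily small $\delta=2^{-k}$, and a probability measure $\nu$ on a $\delta$-separated set of parameters, with $\nu(I)\lesssim k^2|I|^s$ for $|I|\ge\delta$. Moreover, for each $x\in\supp\nu$ there is a union $A_x$ of at most $\delta^{-d'}$ intervals of length $\delta$ with $\mu(\pi_x^{-1}(A_x))\gtrsim k^{-2}$. Apply Lemma~\ref{uniform} with $\mathbb{P}=\mu\times\nu$ and $G=\{(p,x):\pi_x(p)\in A_x\}$. Then \eqref{frostman} holds, and $\Gamma(0,1)\le H(0,0,0,1)+d'$.

Under $\mathbb{P}'$, the mutual information between $p$ and $x$ is at most $\log(1/\mathbb{P}(G'))=o(\log(1/\delta))$. Hence $H(N,N,N,v)=C(N)+H(0,0,0,v)$, and so $\sigma(v)=H(0,0,0,v)$. Applying \eqref{submod} to $z\vee0$ and $(0,0,0,z_3+h)$ gives the reverse of \eqref{sigma}, so $H$ is independent. Therefore \eqref{planar} holds, and $d'\ge\min\{t,(s+t)/2,1\}$. Letting $t\to\dim A$ gives $d'\ge d$, a contradiction.
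\end{proof}

\begin{proof}[Proof of Theorem~\ref{heis}]
For $f(x)=c_0+c_1x+c_2x^2/2$, the points
\[ J(f,x)=\left(f'(x),\;x,\;f(x)-\tfrac12xf'(x)\right)\qquad(x\in\mathbb{R}) \]
form a horizontal line. After a countable decomposition and an isometry, only the lines with $|c_i|\le1$, and the points with $x\in[0,1)$, need to be considered. A computation with the group law shows that $J(f,x)$ and $J(g,x')$ are at distance $O(\delta)$ exactly when
\begin{equation}\label{ball} |x-x'|\lesssim\delta,\qquad|f'(x)-g'(x)|\lesssim\delta,\qquad|f(x)-g(x)|\lesssim\delta^2. \end{equation}
Thus Kor\'anyi $\delta$-balls correspond to the cells of $\mathcal{P}_\delta(2,1,0,1)$. Let $d>\dim A$, and repeat the construction in the proof of Theorem~\ref{curves}, using Kor\'anyi balls. This gives a function $H$ satisfying \eqref{frostman}, with $s$ and $t$ slightly decreased, and $\Gamma(1,1)\le d$.

In cases (1) and (2), modify $\mathbb{P}$ before applying Lemma~\ref{uniform}, by replacing $x$ with a uniformly distributed point of its dyadic $\delta$-interval. This does not affect any cell with $z_3\le1$. By \eqref{transfer}, it ensures that $\sigma'=1$ a.e.\ on $(1,2)$. By \eqref{lip}, $\Gamma(0,2)\le H(2,1,0,2)\le\Gamma(1,1)+1$, and therefore
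\[ d\ge\Gamma(1,1)\ge s+\Gamma(0,2)-\sigma(2). \]
In case (1), it may be arranged that $t\le s$ still holds after the decrease, and Proposition~\ref{small} with $V=2$ gives $d\ge s+2t$. In case (2), apply Proposition~\ref{main} with $V=2$. Since $t\le1$ and $l\le\min\{1,b-a\}$, the right-hand side of \eqref{mainineq} is at least
\[ 2-b+tb+\frac{(1-t)(b-a)-(1-s)l}{2}-\epsilon\ge2t+\frac{(s-t)l}{2}-\epsilon. \]
As $0\le l\le1$, this gives $d\ge\min\{s+2t,3(s+t)/2\}\ge\Psi(s,t)$.

In case (3), for each $\epsilon>0$ the countable decomposition can be chosen so that the resulting family has upper box dimension at most $t+\epsilon$ and positive $\mathcal{H}^{t-\epsilon}_\infty$-content. Carry out the construction with exponents $s-\epsilon_n$ and $t-\epsilon_n$, where $\epsilon_n\to0$, taking $\delta_n$ sufficiently small for each $n$. The limit function satisfies $C(u)=tu$ on $[0,2]$ and $\sigma(v)\ge sv$ on $[0,1]$. Proposition~\ref{regular} gives $d\ge\Psi(s,t)$.

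It remains to construct the examples. Choose integers $L_k\ge 2$ with $L_{k+1}\ge L_k^{10}$, and let $n_k=L_k^3$. For $\theta>0$, let $P_k(\theta)$ be the set of positive integers in $L_k\mathbb{Z}+[0,\theta L_k]$, and let $P_k(0)=\emptyset$. Let $S\subseteq\mathbb{N}$ agree with $P_k(s)$ on $(2n_{k-1},2n_k]$ for every $k\geq 2$. Then $S$ has lower density $s$, and $S\cap[1,2n_k]\subseteq P_k(s)$ for large $k$. For $i=0,1,2$, let $T_i\subseteq\mathbb{N}$ have natural density $\theta_i$ and agree with $P_k(\theta_i)$ on $(L_k^2,2n_k]$ for every $k$.

Write $D(T)$ for the set of sums $\sum_{j\in T}\epsilon_j2^{-j}$ with $\epsilon_j\in\{0,1\}$. Let $\mathcal{F}$ consist of the quadratics with $c_i\in D(T_i)$, and put
\[ A=\{J(f,x):f\in\mathcal{F},\ x\in D(S)\}. \]
The family $\mathcal{F}$ has Hausdorff and packing dimension $t$, and $\dim D(S)=s$.

Let $L=L_k$, $n=n_k$ and $\delta=2^{-n}$, and let $x_0$ be the truncation of $x\in D(S)$ to $n$ binary digits. By \eqref{ball}, the point $J(f,x)$ is determined to within $O(\delta)$ by $x_0$, by $f(x_0)$ to within $\delta^2$, and by $f'(x_0)$ to within $\delta$. There are $\delta^{-s-o(1)}$ choices of $x_0$, and $\delta^{-o(1)}$ choices of the first $L^2$ digits of the $c_i$. Fix these choices.

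If $\theta_0<1$, then $P_k(\theta_1)+P_k(s)$ and $P_k(\theta_2)+P_k(s)+P_k(s)$ are contained in $P_k(\theta_0)$. Up to an error $O(n^2\delta^2)$, the contribution of the other digits to $2f(x_0)$ is therefore a sum $\sum m_j2^{-j}$ over $j\in P_k(\theta_0)\cap[1,2n]$, with integers $0\le m_j\lesssim n^2$. Each of the $2n/L+O(1)$ periods contributes at most $n^{O(1)}2^{\theta_0L}$ possible values. Since $\log n=o(L)$, there are at most $\delta^{-2\theta_0-o(1)}$ values of $f(x_0)$ at resolution $\delta^2$. This is also true, trivially, if $\theta_0=1$. In the same way there are at most $\delta^{-\theta_1-o(1)}$ values of $f'(x_0)$ at resolution $\delta$. Hence $\dim A\le s+2\theta_0+\theta_1=\Psi(s,t)$, and equality holds by case (3).
\end{proof}

\begin{remark}\label{smalls}
The same count shows that the planar set $\{(x,f(x)):f\in\mathcal{F},\ x\in D(S)\}$ has dimension at most $s+\theta_0$. If $s<1/2$ and $3s<t<3-3s$, then by \eqref{theta} this is $2s+t/3$, which is smaller than the bound in Theorem~\ref{curves}.
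\end{remark}

\end{document}
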